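\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{\mathfrak e}
\newcommand{\RR}{\mathfrak R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cp}{cap}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Motion by mean curvature for the Allen-Cahn equation with a noise that does not vanish}
\author{Claude}
\date{Autonomous unpublished manuscript}

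\begin{document}
\begin{abstract}
We consider the Allen-Cahn equation in dimension $d\geq3$, perturbed by multiplicative Gaussian kicks which are isotropic and have finite range of dependence. The strength of the noise is small but fixed, and so are its correlation length and time. We prove that, almost surely, the long time, large space limit is a front moving by mean curvature with a deterministic effective mobility. The convergence holds for all times and past singularities. We also show that planar fronts stay flat up to a subpolynomial height. The proof is an induction on scales which uses (i)~an identity expressing the Euclidean invariance of the noise, (ii)~a regularity theory for nearly flat fronts, which may have overhangs and several sheets, and (iii)~a renewal argument for the averaged linearized equation.
\end{abstract}
\maketitle
\pagestyle{plain}
\noindent{\bf AMS Class. Numbers:} 60H15, 35K57, 35B27, 35D40, 82C24.

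\section{Introduction}
The boundary between two symmetric phases of a noisy system is expected to move, at large scales, by mean curvature. The noise should survive in the limit only through the value of a mobility. We prove this for a bistable reaction-diffusion equation whose noise is not made weaker, slower or smoother as the scale grows.
\smallskip

The equation is
\begin{equation}\label{ac}
u_t-\Delta u+f(u)=0\ \text{ in }\R^d\times(n,n+1],\qquad u(\cdot,n+)=F(u(\cdot,n),\delta G_n),\qquad n=0,1,\dots,
\end{equation}
where
\begin{equation}\label{af}
f\in C^\infty(\R)\ \text{is odd},\quad f(1)=0,\quad f'(1)>0>f'(0)\quad\text{and}\quad f<0\ \text{in }(0,1),
\end{equation}
the kick $F$ is the flow $F_r=g(F)$, $F(u,0)=u$, of a function $g$ such that, for some $b\in(0,1)$,
\begin{equation}\label{ag}
g\in C^\infty(\R)\ \text{is even, positive in }(-b,b)\text{ and zero elsewhere},
\end{equation}
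and $G_n=K\star W_n$, with $W_0,W_1,\dots$ independent white noises on $\R^d$ and, for some $c,m>0$,
\begin{equation}\label{aK}
0\le K\in C^3_c(B_1)\ \text{is radial},\quad \textstyle\int K=1\quad\text{and}\quad \hat K(\xi)\geq c(1+|\xi|)^{-m}.
\end{equation}
Wendland's functions \cite{wen} satisfy \eqref{aK}. Thus \eqref{ac} is the version of $du=(\Delta u-f(u))dt+\delta g(u)\circ dW$, with $W$ a spatially correlated Wiener process, in which each unit increment of $W$ is delivered at once. It describes a double-well potential whose relative depths fluctuate in space and time. Kicked equations are common in the theory of randomly forced pde; see Kuksin and Shirikyan \cite{ks}.
\smallskip

We keep $\delta$ fixed and study $u^\ep(x,t)=u(x/\ep,t/\ep^2)$, where the initial datum may depend on $\ep$. For $w_0\in \mathrm{BUC}(\R^d)$, the generalized motion with normal velocity $-\mu\tr[Dn]$ is described (see \cite{cgg,es}) by the unique viscosity solution of
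\begin{equation}\label{ls}
w_t=\mu\tr\big[(I-\widehat{Dw}\otimes\widehat{Dw})D^2w\big]\ \text{ in }\R^d\times(0,\infty),\qquad w(\cdot,0)=w_0,
\end{equation}
with $\hat p=p/|p|$. Our main result is the following.

\begin{theorem}\label{main}
Assume $d\geq3$, \eqref{af}, \eqref{aK}, and \eqref{ag} with $b>b_0$, where $b_0<1$ depends only on $d$ and $f$. There exist $\delta_0>0$ and, for each $\delta\in(0,\delta_0)$, a constant $\mu=\mu_\delta>0$ such that the following holds almost surely. If $w$ solves \eqref{ls}, $|u^\ep(\cdot,0)|\le1$ and $u^\ep(\cdot,0)\to\pm1$ locally uniformly in $\{\pm w_0>0\}$, then, as $\ep\to0$,
\[u^\ep\to\pm1\ \text{ locally uniformly in }\{(x,t)\in\R^d\times(0,\infty):\pm w(x,t)>0\}.\]
Moreover, $\mu_\delta\to1$ as $\delta\to0$.
\end{theorem}

Let $q$ be the standing wave, that is, $q''=f(q)$, $q(0)=0$ and $q(\pm\infty)=\pm1$. The proof also gives the following bound on the roughness of planar fronts.

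\begin{theorem}\label{flat}
Under the same assumptions, let $u(x,0)=q(x_d)$. Almost surely, for all large $t$, every point $(x,s)$ with $|x|\le t$, $s\le t$ and $|u(x,s)|<b$ satisfies $|x_d|\le\exp(\sqrt{\log t})$.
\end{theorem}

For $\delta=0$, Theorem~\ref{main} is due to Evans, Soner and Souganidis \cite{ess}; see also \cite{bss,bs}. Funaki \cite{fu} and Weber \cite{we} added a noise which is constant in space and obtained a randomly forced curvature flow for short times. Lions and Souganidis \cite{lso}, whose paper is our starting point, proved that result for all times. Recently Xu and Zhou \cite{xz} allowed, for short times, a macroscopic dependence on $x$. In the variables of \eqref{ac}, the forcing in all these works tends to zero with $\ep$. The noise also vanishes in the derivations of mean curvature flow from Ising models with Kac potentials \cite{dopt,kso}, where the range of the interaction diverges. For small translation invariant noise, van den Bosch and Hupkes \cite{vh1,vh2} proved the stability of planar waves, but only over times that are finite for each noise strength.
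\smallskip

The problem at fixed noise goes back to Ohta, Jasnow and Kawasaki \cite{ojk} and Spohn \cite{sp}. Limits of this kind are known for effective models, in which the interface is a graph by definition \cite{fs,cds}, and for the planar Ising model at zero temperature \cite{lst}. Driven fronts in random media, for which we refer to \cite{fi}, have a different scaling and a first-order limit. As far as we know, Theorem~\ref{main} is the first derivation of motion by mean curvature from a reaction-diffusion equation with a non-vanishing short range noise. We do not treat $d=2$, large $\delta$, additive noise or noise acting continuously in time, and we do not compute $\mu_\delta-1$.
\smallskip

There are two difficulties. First, the noise moves the front with speed of order $\delta$ and the curvature only with speed of order $\ep$, so no finite expansion in $\delta$ is accurate enough. Second, large kicks occur with positive density. They fold and break the front, which therefore cannot be treated as a graph.
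\smallskip

We study the linearized equation averaged over the noise. The Euclidean motions provide exact solutions, and slowly varying motions provide approximate ones, with an error proportional to the curvature. We show that this error homogenizes. As in the work of Bricmont and Kupiainen \cite{bk} and Sznitman and Zeitouni \cite{sz} on random environments, a symmetry removes the drift and the smallness of the noise starts an induction on scales. We also borrow the barriers of Fife and McLeod \cite{fm}, the asymptotic smoothing of Hairer and Mattingly \cite{hm}, the idea of Russo's formula \cite{ru}, the hierarchical repair of defects of G\'acs \cite{ga}, and the use of martingale concentration in homogenization, as in \cite{acs}.
\smallskip

Section~2 contains the basic identities for the linearized equation. In section~3 we formulate a barrier property $\bB(t)$ and derive from it the regularity of nearly flat fronts. In section~4 we formulate a homogenization property $\bH_k$ and derive from it bounds on the averaged linearized equation. In section~5 we prove $\bH_k$ and construct $\mu$. In section~6 we prove $\bB(t)$, which closes the induction, and then the theorems.
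\smallskip

We write $x=(y,z)\in\R^{d-1}\times\R$. The heat kernel on $\R^{d-1}$ is $\Gamma_t$, and $\bar\Gamma_t=C\Gamma_{Ct}$. We fix a smooth even cutoff $\zeta$ with $1_{[-1,1]}\le\zeta\le1_{[-2,2]}$. The constants $c,C$ never depend on $\delta$, which is chosen last. A quantity is negligible at scale $s$ if it is $O(s^{-p})$ for every $p$. We do not indicate the rounding of large times to integers.

\section{The linearized equation}
A state is a measurable function $\R^d\to[-1,1]$, and $u_n=u(\cdot,n)$. We denote by $P_n$ the Markov semigroup of \eqref{ac}, and by $\E_n$ and $\|\cdot\|_{p,n}$ the expectation and the $L^p$ norm conditional on $\cF_n=\sigma(W_i:i<n)$. Unless stated otherwise, $p\le100$. The comparison principle holds, $u_n$ is bounded in every $C^m$ for $n\geq1$, and the law of the dynamics is invariant under the isometries of $\R^d$ and under $u\mapsto-u$. We use the symmetric versions of all statements without comment.
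\smallskip

A solution in a subdomain is a function with values in $[-1,1]$ which solves \eqref{ac} there; no boundary condition is imposed. The front is the set $\{|u|<b\}$, and
\[h^+(y)=\sup\{z:u(y,z)<b\},\qquad h^-(y)=\inf\{z:u(y,z)>-b\}.\]
The front over a set of $y$'s is said to lie in a slab if the graphs of $h^\pm$ do. The kicks act only on the front, and $f'\geq c$ on $[b,1]$. Hence the maximum principle gives a constant $C_0$ such that
\begin{gather}
u_n\geq b\ \text{in }B(x,C_0)\quad\Longrightarrow\quad u(x,\cdot)\geq b\ \text{in }[n,n+1],\label{speed}\\
u\geq b\ \text{in }B(x,r)\times[s,t]\quad\Longrightarrow\quad 1-u(x,t)\le Ce^{-cr}+e^{-c(t-s)}\sup_{B(x,r)}(1-u(\cdot,s)).\label{tail}
\end{gather}

Let $J_n(\tilde x,x)\geq0$ be the kernel of the derivative of $u_0\mapsto u_n$. Since $0<F_u(u,r)\le e^{C|r|}$, the Feynman-Kac formula gives, for $n\geq1$,
\begin{equation}\label{cone}
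\|J_n(\tilde x,x)\|_p\le e^{Cn-|x-\tilde x|}.
\end{equation}
The same bound applies to differences of solutions and, by parabolic regularity and Duhamel's formula, to derivatives in $\tilde x$ and second variations. If $u_0\geq b$ in $B(x,Cn)$, with $C$ large, then \eqref{speed} and the same formula give
\begin{equation}\label{bulk}
\|J_n(\tilde x,x)\|_p\le Ce^{-c(n+|x-\tilde x|)}.
\end{equation}
An observable is a bounded $C^1$ function $\Phi$ of the state, whose derivative $D\Phi(u,\cdot)$ is dominated by an exponentially decaying function. Then $\langle DP_n\Phi(u_0),v\rangle=\E\langle D\Phi(u_n),J_nv\rangle$.
\smallskip

A \emph{modification} of the noise consists of adding $r1_{B(\xi,d+1)}$ to one $W_i$, with $\xi\in\R^d$ and $|r|\le1$. A positive function $Z$ of the noise has \emph{order} $\alpha$ if a modification changes $\log Z$ by at most $\alpha$. For an event $E$, let $D_E$ be the least number of modifications which bring the noise into $E$, and set $\cp E=\E e^{-D_E}$. This capacity dominates the probability and is subadditive. It is multiplicative for events which depend on the noise in regions more than $2d+2$ apart. The sets below are analytic, and hence measurable for the completed measure.

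\begin{lemma}\label{split}
If $b_0$ is close to $1$ and $\delta$ is small, the following hold for every state $u_0$.

(i) There are random linear maps $v\mapsto v_n$ and $v\mapsto M_n(v)$ such that
\begin{equation}\label{ibp}
\langle DP_n\Phi(u_0),v\rangle=\E[\Phi(u_n)M_n(v)]+\E\langle D\Phi(u_n),v_n\rangle .
\end{equation}
The kernel of $v\mapsto v_n$ satisfies \eqref{bulk}, and $\|M_n(v)\|_p\le C\delta^{-1}\min(\|v\|_{L^1},e^{Cn}\|v\|_{L^2})$.

(ii) If $Z$ has order $1$, then
\begin{equation}\label{russo}
\E[J_n(\tilde x,x)Z]\le C\delta^{-1}e^{-(|x-\tilde x|-Cn)_+}\|Z\|_2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\varsigma\in C_c^\infty((-b,b);[0,1])$ equal $1$ on $[-b_0,b_0]$, and let $J^{(i)}$ be the derivative of $u_i\mapsto u_{i+1}$. Set $v_1=J_1v$ and $v_{i+1}=J^{(i)}[(1-\varsigma(u_i))v_i]$.

By compactness and the strong maximum principle, if $i\geq1$ and $u_i(x)\geq b_0$, then $u_i$ is as close to $1$ as we wish, in a ball about $x$ as large as we wish, provided $b_0$ is close to $1$. This persists during the next time step with a probability which tends to $1$ as $\delta\to0$. Hence
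\[\Big\|\int J^{(i)}(\tilde x,x)e^{c|x-\tilde x|}d\tilde x\Big\|_{p,i}\le e^{-f'(1)/2}\quad\text{if }|u_i(x)|\geq b_0.\]
Minkowski's inequality and parabolic regularity now give \eqref{bulk} for the kernel of $v_n$ and for the local suprema of all its derivatives.

Define $k_i$ by $\delta K\star k_i=\varsigma(u_i)v_i/g(u_i)$. By \eqref{aK}, $1/\hat K$ is smooth and its derivatives grow polynomially. Thus $k_i\in L^2$, and it decays faster than any power away from the support of $v$. The derivative of $u_n$ when each $W_i$ is moved in the direction $k_i$ is $J_nv-v_n$, since both satisfy the same recursion. Because $k_i$ is $\cF_i$-measurable, Gaussian integration by parts gives (i) with $M_n(v)=\sum_{1\le i<n}\langle k_i,W_i\rangle$.

For (ii), let $v$ be the Dirac mass at $x$, and let $\partial_{i,\xi}$ be the derivative in the direction of the modification at $(i,\xi)$. The function $K\star1_{B(\xi,d+1)}$ is nonnegative and equals $1$ on the unit cube $\square_\xi$ about $\xi$. By monotonicity,
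\[J_n(\tilde x,x)\le v_n(\tilde x)+C\delta^{-1}\sum_{1\le i<n}\sum_{\xi\in\Z^d}\|v_i\|_{L^\infty(\square_\xi)}\,\partial_{i,\xi}u_n(\tilde x).\]
Condition on everything except the Gaussian coordinate $r$ of $W_i$ along $1_{B(\xi,d+1)}$, and call its density $\varpi$. As a function of $r$, $u_n(\tilde x)$ is nondecreasing with values in $[-1,1]$. Since $Z$ has order $1$, it follows that $\int\partial_ru_n\,Z\varpi\le2\sup Z\varpi\le C\int Z\varpi$. Summing over $i$ and $\xi$ gives the bound $C\delta^{-1}\|Z\|_2$, and we combine it with \eqref{cone}.
\end{proof}

We now use the Euclidean invariance. Let $S'(n+1,t)$ be the propagator of $\partial_t-\Delta+f'(u)$. For a vector field $V$, with symmetrized gradient $e(V)$, set
\begin{align*}
\cR_n[V]&=\int_n^{n+1}S'(n+1,t)\big(2e(V):D^2u+\Delta V\cdot Du\big)dt+\delta S'(n+1,n)\big(g(u(\cdot,n+))G^V_n\big),\\
G_n^V(x)&=\int\big[(V(\xi)-V(x))\cdot DK(x-\xi)-\tfrac12\operatorname{div}V(\xi)K(x-\xi)\big]W_n(d\xi).
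\end{align*}

\begin{lemma}\label{wardlem}
If $u_n$ is bounded in $C^2$ and $V$ is smooth with bounded derivatives, then
\begin{equation}\label{ward}
\langle DP_1\Phi(u_n),V\cdot Du_n\rangle=\E_n\langle D\Phi(u_{n+1}),V\cdot Du_{n+1}+\cR_n[V]\rangle .
\end{equation}
With $[a](x)=\sup_{\tilde x}e^{-|x-\tilde x|}|a(\tilde x)|$, we have, also for $V$ of polynomial growth,
\begin{equation}\label{resbd}
\|\cR_n[V](x)\|_{p,n}\le C\big[|e(V)|+|D^2V|\big](x)\,\big[(1-|u_n|)^{1/2}\big](x).
\end{equation}
\end{lemma}
\begin{proof}
Between kicks, $(\partial_t-\Delta+f'(u))(V\cdot Du)=-2e(V):D^2u-\Delta V\cdot Du$. At the kick, $V\cdot Du(\cdot,n+)=F_u\,V\cdot Du_n+\delta g(u(\cdot,n+))V\cdot DG_n$. The operator $V\cdot D+\frac12\operatorname{div}V$ generates a unitary group in $L^2$, which preserves the law of $W_n$. The derivative of $G_n$ along this group is $V\cdot DG_n+G_n^V$, while that of $\E_n\Phi(u_{n+1})$ is zero. These three facts give \eqref{ward}.

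Since $K$ is radial, the integrand of $G^V_n(x)$ is bounded by $C\sup_{B(x,1)}|e(V)|$. Moreover, $|Du_n|+g(u(\cdot,n+))\le C(1-|u_n|)^{1/2}$. Now \eqref{resbd} follows from the heat kernel bounds.
\end{proof}

\section{Barriers and the regularity of nearly flat fronts}
Let $\beta\in(0,1/(10d))$ be a small constant, to be fixed in section~5, and let $\gamma=40/\beta$. We set
\[\rho_0=\delta^{-1/1000},\qquad t_*=\delta^{-1/4},\qquad s_0=\exp((\log\delta)^2),\]
and, with $\lambda_0$ a large constant,
\[L_j=\log\rho_j=\log\rho_0+j^{1/\beta}\sqrt{\log\rho_0},\qquad t_j=\rho_j^2,\qquad\lambda_j=\lambda_0(4/3)^j,\qquad a_j=L_j^\gamma .\]
Then $\exp(c\sqrt{L_j})\le\rho_{j+1}/\rho_j\le\rho_j^{o(1)}$, uniformly in $j$ as $\delta\to0$. Let $\lambda(t)=\lambda_j$ for the first $j$ with $t_j\geq t$. We have $\lambda(t)\le C\exp((\log t)^\beta)$ and
\begin{equation}\label{growth}
\min\big(\lambda(t),\lambda(t^2)/\lambda(t)\big)\geq\exp(c(\log t)^{\beta/2})\quad\text{if }t\geq t_0^2.
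\end{equation}
Losses and gains are measured respectively by
\[\ell(t)=\exp((\log_+t)^{2\beta})\quad\text{and}\quad\ee(t)=\exp(-(\log_+t)^{3\beta}).\]
Let $k(s)$ be the last $k$ with $t_k\le s^{1/20}$. We put $\mu(s)=1$ for $s\le s_0$ and $\mu(s)=\mu_{k(s)}$ for $s>s_0$. The numbers $\mu_k\in[1/2,2]$ are constructed in the course of the induction.
\smallskip

Let $\cG(t)$ be the set of $\varphi:\R^{d-1}\to\R$ with $\|D^i\varphi\|_\infty\le\ell(t)t^{-i/2}$ for $1\le i\le5$, and let $\pi(t)=\lambda(t^{1/10})/(\log t)^2$. For $t\geq t_*^{1/2}$, the barrier property is the following.
\smallskip

\noindent$\bB(t)$: {\it Let $\varphi_0\in\cG(t)$, $\varphi_0(0)=0$ and $\varphi_n=e^{n\mu(\sqrt t)\Delta}\varphi_0$. Outside an event of capacity at most $\exp(-(\log t)^{4\gamma})$, the following holds for all $R\in[2\sqrt t,t^2]$, all $m\le t$ and all solutions in $\cD\times[0,m]$, where $\cD=(-R,R)^{d-1}\times\R$ or, if $t>t_*$, also $\cD=(-R,R)^d$. Suppose that $u_n\geq b$ on $\{z>\varphi_n\}$, in all of $\cD$ for $n=0$, and within distance $\sqrt t$ of $\partial\cD$ for all $n\le m$. Then $u_n\geq b$ on $\cD\cap\{z>\varphi_n+\pi(t)\}$ for all $n\le m$.}
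\smallskip

For solutions in $\R^d$ and $\varphi_0\in\frac34\cG(t)$, the lateral condition can be dropped. Indeed, take $R=t^2$, add to $\varphi_0$ a ramp of slope $t^{-1/2}$ in $\{|y|>t\}$, and use \eqref{speed}. The conclusion then holds for $|y|\le t/2$ with $\pi(t)+1$ in place of $\pi(t)$.
\smallskip

At the first scales we use two deterministic lemmas.

\begin{lemma}\label{fm}
Let $\varphi_s=\Delta\varphi$ for $0\le s\le t$, $\xi=(z-\varphi)/\sqrt{1+|D\varphi|^2}$, and $e(s)=\||D\varphi|^2|D^2\varphi|+|D^2\varphi|^2\|_\infty$. Let $u$ be a solution in $(-R,R)^{d-1}\times\R\times[0,t]$ whose kicks have size at most $\eta$. Assume that $|D\varphi|$ and $\bar\eta=\eta(1+t)+\sup e+\int e$ are small. If $\kappa\le2(1-b)$ and $u\geq q(\xi)-\kappa$ on the parabolic boundary, then, at distance $r$ from this boundary,
\[u\geq q(\xi-C\kappa-C\bar\eta)-C\kappa e^{-cr}-C(\eta+\sup e).\]
\end{lemma}
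\begin{proof}
A computation gives $|\xi_s-\Delta\xi|+||D\xi|^2-1|\le Ce(s)(1+\xi^2)$. Let
\[\mathsf k=\kappa e^{-c^2s}+\kappa\sum_\Sigma e^{-c\dist(y,\Sigma)}+\mathsf k_0(s),\qquad \underline u=q(\xi+C_1(\mathsf k-\mathsf p))-\mathsf k .\]
Here $\Sigma$ runs over the lateral faces, $\mathsf k_0'=-c^2\mathsf k_0+Ce$, $\mathsf k_0(0)=0$, $\mathsf p'=Ce$ and $\mathsf p(0)=2d\kappa$. At each kick both $\mathsf k_0$ and $\mathsf p$ jump by $\eta$, so that $\underline u$ drops by $\eta$. For small $c$ and $\mathsf k$ we have $f(q-\mathsf k)-f(q)+c^2\mathsf k\le Cq'\mathsf k$. Since $|q''|\le Cq'$,
\[\underline u_s-\Delta\underline u+f(\underline u)\le q'\mathsf k\,\big(-c^2C_1+C+CC_1|D\varphi|+CC_1^2\mathsf k\big).\]
The right side is nonpositive if $C_1$ is large and $b_0$ is close to $1$. Hence $\underline u\le u$.
\end{proof}

Only the kicks at points where $u$ and $\underline u$ both lie in $(-b,b)$ matter in this proof. The event that $|G_n(x)|\geq\delta^{-1/2}$ for some $|x|+n\le\delta^{-1}$ has capacity at most $\exp(-c\delta^{-1/2})$. Therefore $\bB(t)$ holds for $t\le t_*$, even with a constant in place of $\pi(t)$.
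\smallskip

The next lemma is a quantitative form of a Liouville theorem of Berestycki and Hamel \cite{bh}.

\begin{lemma}\label{holder}
Assume that the front over $B(y,\rho_0)\times[n-t_0/2,n]$ lies in a slab of width $\lambda_0$ and that the kicks there are $O(\delta^{1/2})$. Then, for $\rho_0^{1/2}\le r\le\rho_0/4$, there is $z_0$ such that $|u_n-q(z-z_0)|\le C(r/\rho_0)^c$ in $B(y,r)\times\R$.
\end{lemma}
\begin{proof}
Let $Q_r=B(y,r)\times\R\times[n-r^2,n]$. Suppose that, for some $a$ and some $\lambda\in[\rho_0^{-1/2},C]$,
\[q(z-a)-\rho_0^{-1}\le u\le q(z-a+\lambda)+\rho_0^{-1}\quad\text{in }Q_r.\]
By Lemma~\ref{fm} this holds for $r=\rho_0/4$. It suffices to find $\theta,c>0$ such that, if $r\geq\rho_0^{1/2}$, then it holds in $Q_{\theta r/2}$ with $(1-c)\lambda$ in place of $\lambda$.

Fix a half-integer time near $n-\theta^2r^2$. By symmetry we may assume that, at this time and at height $a$, $u$ is above the mean of its two bounds on at least half of $B(y,\theta r)$. Let $H$ be large. By Harnack's inequality, a quarter of a time unit later we have $u-q(z-a)\geq c_H\lambda$ for $|z-a|\le H$, over the unit neighborhood of this set.

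Let $0\le\mathsf p\le1$ be a smooth function supported in the neighborhood and equal to $1$ on the set. We apply Lemma~\ref{fm} to the caloric function with initial value $a-c'\lambda\mathsf p$, where $c'\ll c_H$. Its hypothesis holds with
\[\kappa=Cc'\lambda(e^{-cH}+e^{-c/\theta^2}+c')+\rho_0^{-1},\]
and $\bar\eta\le C(c'\lambda)^2+\rho_0^{-1}$. In $Q_{\theta r/2}$ the caloric function is at most $a-c_dc'\lambda$, with $c_d$ dimensional. The function $\mathsf k$ in the proof of Lemma~\ref{fm} is at most $\rho_0^{-1}$ there, because $e\le Cs^{-2}$ after a time $s$. We conclude by choosing $H$, $\theta$ and then $c'$.
\end{proof}

We call $u_n$ \emph{planar at $y$} if this conclusion holds with $r=\rho_0^{1/2}$.
\smallskip

At larger scales flatness does not improve by itself, since three parallel sheets may persist for a very long time. We therefore keep track of places where the front is known to be a single sheet. Let $\osc(y,r)=\sup_{B(y,r)}h^+-\inf_{B(y,r)}h^-$, and let $\Lambda$ be a large dimensional constant. A state has a \emph{$j$-seed} at $y_0$ if
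\[\osc(y,\rho_j/L_j)\le\lambda_j/10\quad\text{for all }y\in B(y_0,\Lambda\rho_j)\]
and, when $j\geq1$, it has $(j-1)$-seeds at two points of $B(y_0,2\rho_j)$ which are at least $\rho_j$ apart.
\smallskip

A \emph{$j$-box} is a point $Q=(y_0,z_0,n)\in\Z^d\times\mathbb N$, together with the $j$-cylinder $B(y_0,L_j^2\rho_j)\times\R\times[n,n+3t_j]$. The cylinder is \emph{flat} if the front in it lies in a slab of width $\lambda_j$, and $Q$ \emph{carries} it if $z_0$ is in that slab. The cylinder is \emph{good} if it is flat and $u_n$ has a $j$-seed at $y_0$. The sub-boxes of $Q$ are the $(j-1)$-boxes with height within $2\lambda_j$ of $z_0$ whose cylinders lie in that of $Q$.

\begin{lemma}\label{seed}
Assume $\bB(t)$ for $t\le3t_j$. Each $j$-box $Q$ has a failure event $E_Q$, which depends only on the noise within distance $1$ of its cylinder, with $\cp E_Q\le\exp(-L_j^{3\gamma})$. Outside $E_Q$, the following hold for every solution for which the cylinder is good and carried by $Q$.

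(i) There are $j$-seeds at all points of $B(y_0,\rho_j/500)$ at all times in $[n+t_j,n+2t_j]$. If $j=0$, the state is also planar there.

(ii) If no sub-box fails, all $(j-1)$-cylinders centered in $B(y_0,\rho_j)$ and starting in $[n+t_j/2,n+2t_j]$ are good. If, in addition, $u_n$ has $(j-1)$-seeds throughout this ball, so are those starting at $n$ or in $[n+t_{j-1},n+t_j/2]$.
\end{lemma}
\begin{proof}
For $j=0$, let $E_Q$ be the event that $|G|\geq\delta^{-1/2}$ somewhere in the cylinder within distance $\lambda_0$ of $z_0$, and use Lemma~\ref{holder}. Now let $j\geq1$. We drop the index from $\rho_j,\lambda_j,L_j$ and take $n=0$.
\smallskip

\emph{Step 1: comparison with the heat equation.} There is a deterministic sequence $\vartheta$, with $\vartheta_0=0$ and increments in $[1/2,2]$, such that the following holds outside an event of capacity $\frac12\exp(-L^{3\gamma})$. For every solution whose cylinder is flat and carried by $Q$, all $m\le m'\le3\rho^2$, and every $\varphi$ with $|\varphi-z_0|\le\lambda$ and $\|D^i\varphi\|_\infty\le C\lambda\rho^{-i/2}$ for $1\le i\le5$,
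\begin{equation}\label{heat}
h^+(\cdot,m)\le\varphi\quad\Longrightarrow\quad h^+(\cdot,m')\le e^{\vartheta_{m'-m}\Delta}\varphi+\lambda/100\ \text{ in }B(y_0,L\rho),
\end{equation}
and similarly for $h^-$.

If $t_j\le t_*$, this follows from Lemma~\ref{fm}, since $\lambda_0$ is large. Otherwise we use $\bB(t)$ on consecutive intervals of lengths $t=\rho,\rho,2\rho,4\rho,\dots$, with $R=L\sqrt t$, about each lattice point. To meet the lateral condition, we raise the current barrier above the slab outside half of the cube. Near the center this changes its evolution by at most $\lambda e^{-cL^2}$. We then replace it by a larger element of a fixed $\lambda L^{-2}$-net of such functions, which has at most $\exp(CL^{3d})$ elements. There are $O(L)$ intervals. Each loses $C\lambda L^{-2}$ in height and $CL\sqrt t$ in radius. A union bound proves the claim.

Let $E_Q$ be the event that \eqref{heat} is violated, or that two sub-boxes fail whose axes are more than $3L^2\rho_{j-1}$ apart. It is local, because \eqref{heat} is a statement about solutions in the cylinder. Its capacity is at most $\frac12\exp(-L^{3\gamma})+\rho^C\exp(-2L_{j-1}^{3\gamma})\le\exp(-L^{3\gamma})$. Outside $E_Q$, the axes of all the failing sub-boxes lie in one ball $B'$ of radius $3L^2\rho_{j-1}$.
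\smallskip

\emph{Step 2: flatness spreads.} Mollifying local suprema and infima of $h^\pm(\cdot,0)$ at the scale $\rho/(4L)$, we find $\varphi^-\le h^-\le h^+\le\varphi^+$ with $\varphi^+-\varphi^-\le\lambda$ everywhere and $\varphi^+-\varphi^-\le\lambda/10$ in $B_1=B(y_0,\Lambda\rho)$. Let $B_2=B(y_0,\Lambda\rho+\rho/200)$. If $\Lambda$ is large, $e^{\vartheta_m\Delta}1_{B_1}\geq0.45$ in $B_1$ for $m\le3\rho^2$, and in $B_2$ for $\rho^2/4\le m\le3\rho^2$. There the two bounds in \eqref{heat} differ by at most $0.62\lambda$, and they vary by $o(\lambda)$ over a $(j-1)$-cylinder. Since $\lambda_{j-1}=0.75\lambda$, all the $(j-1)$-cylinders in these regions are flat.
\smallskip

\emph{Step 3: seeds spread.} One of the two initial $(j-1)$-seeds is far from $B'$. We apply (i) at level $j-1$ repeatedly, along paths which avoid $B'$. This is possible because $d-1\geq2$, and it takes a time $C\rho\rho_{j-1}\ll\rho^2$. Hence there are $(j-1)$-seeds at all points of $B_2\setminus3B'$ at all times in $[\rho^2/2,2\rho^2]$. If no sub-box fails, no ball has to be removed, and (ii) follows.
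\smallskip

\emph{Step 4: the seed is restored.} Let $m'\in[\rho^2,2\rho^2]$ and $m=m'-\rho^2/L$. We construct $\varphi^\pm$ at time $m$, now at the scale $\rho_{j-1}/(4L_{j-1})$. Their difference is at most $\lambda$ everywhere and at most $\lambda_{j-1}/10=0.075\lambda$ in $B_2\setminus3B'$. At time $m'$ their evolutions differ by at most $0.075\lambda+o(\lambda)$ in $B(y_0,\Lambda\rho+\rho/400)$, and their slopes are $O(\lambda\sqrt L/\rho)$. By \eqref{heat}, $\osc(\cdot,\rho/L)\le0.095\lambda+o(\lambda)$ there. Together with Step~3, this proves (i).
\end{proof}

A state is \emph{$k$-prepared} (about the origin) if it has $j$-seeds at all $|y|\le4e^{a_k}$, for all $j\le k$ with $L_j\geq\sqrt{L_k}$. In the rest of this section and in the next we assume $\bB(t)$ for $t\le T/2$, and we are in one of two settings.
\begin{itemize}
\item[(I)] $u_0$ is $k$-prepared, $T=2t_k$ and $\log t_k\geq|\log\delta|^{3/2}$. We set $n_0=t_{j+2}$ for the first $j$ with $L_j\geq\sqrt{L_k}$. Note that $\delta^{-1}n_0=T^{o(1)}$.
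\item[(II)] $u_0=q(z-\varphi(y))$ with $\varphi\in\cG(T)$ and $T\geq t_*$. We let $k$ be the last index with $t_k\le\sqrt T$, and $n_0=0$. Here $u_0$ has $j$-seeds everywhere for all $j\le k$.
\end{itemize}
Let $E_*$ be the event that the following is violated for some $|y|\le2e^{a_k}$: the $(k-1)$-cylinders centered at $y$ and starting at $0$ or in $[t_{k-1},3T]$ are good, and the front over $B(y,\sqrt T)\times[0,3T]$ lies in a slab of width $\ell(T)^2$. Then $\cp E_*\le e^{-2a_k}$. Indeed, in both settings $h^\pm(\cdot,0)$ are within $\lambda_k/10$ of a function in $\frac34\cG(T/2)$, whose caloric extension varies by $o(\lambda_k)$ over $(k-1)$-cylinders. Seven applications of $\bB(T/2)$ give the flatness and the slab, and Lemma~\ref{seed}(i) gives the seeds.
\smallskip

We now define a weight which measures how close the noise is to failing near $(x,n)$. Let
\begin{gather*}
X_j(x,n)=1+e^{a_j}\sum_Q(1+|(x,n)-Q|)^{-d-2}\,\E_ne^{-D_{E_Q}}\quad\text{for }j<k,\\
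X_k(x,n)=1+\min(|y|,e^{a_k})+e^{a_k}\E_ne^{-D_{E_*}},\qquad
\omega=\prod_{j\le k}X_j^{\alpha_j},\qquad\alpha_j=L_j^{2-\gamma},
\end{gather*}
where the sum is over the $j$-boxes which start at or after $n-t_{j+2}$. The level $j$ is \emph{bad} at $(x,n)$ if $X_j(x,n)>e^{a_j/2}$. In this case $X_j^{\alpha_j}\geq\exp(L_j^2/2)$, which exceeds every fixed power of $\rho_j/\delta$.

Each $X_j$ has order $1$ and is at most $Ce^{a_j}$, and
\[\E_nX_j(\tilde x,n+s)\le(1+s+|x-\tilde x|)^{d+2}X_j(x,n).\]
If $j<k$, then $\E X_j\le2$, and the left side is at most $2$ when $s\geq t_{j+2}$, by independence. Given $s$, call the level $j$ low if $L_j\le(\log s)^{\beta/10}$, and high otherwise. Then
\begin{equation}\label{lowhigh}
\prod_{\rm low}X_j^{\alpha_j}\le\exp(C(\log s)^{3\beta/10})\qquad\text{and}\qquad\sum_{\rm high}\alpha_j\le(\log s)^{-2}.
\end{equation}
Since $\sum_j\alpha_j$ is small, H\"older's inequality gives
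\begin{equation}\label{drift}
\|\omega(\tilde x,n+s)\|_{p,n}\le C\ell(s+|x-\tilde x|)\,\omega(x,n),
\end{equation}
with an additional factor $\exp(-L_j^2/2)$ on the right if $j<k$ is bad at $(x,n)$ and $s\geq t_{j+2}$.
\smallskip

A point $(x,n)$ with $n_0\le n\le T$ is \emph{$s$-regular} if the front of $u_n$ contains a point $(\bar y,\bar z)\in B(x,\rho_0)$, and neither the level $k$ nor any level with $t_{j+2}\geq s/4$ is bad at $(x,n)$. If $s\geq T^c$, then, by Markov's inequality, all the front points with $|y|\le T^C$ and $n_0\le n\le T$ are $s$-regular outside an event of negligible probability.

\begin{lemma}\label{reg}
Let $(x,n)$ be $s$-regular and $s\le T$. Outside an event whose $\cF_n$-conditional probability is negligible at scale $s$, we have, for all $|\tilde y-y|\le s$:

(a) $|h^\pm(\tilde y,m)-\bar z|\le C\ell(s)^C(1+|\tilde y-y|/\sqrt s)$ for $m\in[n,n+2s]$;

(b) if $s\geq t_0^{20}$, then $u_m$ is $k(s)$-prepared about $\tilde y$ for $m\in[n+s/2,n+2s]$;

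(c) if $0\le s\le s_0$, then $u_{n+s}$ is planar at $\tilde y$.

\noindent In (c) the exceptional probability is also negligible at scale $1/\delta$.
\end{lemma}
\begin{proof}
Outside $E_*$ the cylinders of level $k-1$ are good, and we descend by Lemma~\ref{seed}(ii). Suppose that we want the conclusions of that lemma at level $i$, at a time $m\geq n$ and within distance $D\geq s$ of $(y,n)$. For each $j\geq i$, this involves only $j$-boxes which start after $m-t_{j+2}$ and lie within $CD+t_{j+2}$ of $(x,n)$; their heights are controlled by the flatness at the level above. Early times are covered by the second part of Lemma~\ref{seed}(ii) and the choice of $n_0$. In setting (II), planarity up to time $3t_0$ follows directly from Lemma~\ref{fm}.

If $t_{j+2}\geq s/4$, the level $j$ is not bad, and the conditional probability that one of these boxes fails is at most $(CD+t_{j+2})^{d+2}e^{-a_j/2}$. That of $E_*$ is at most $e^{-a_k/2}$. If $t_{j+2}<s/4$ and $m\geq n+s/2$, the boxes are independent of $\cF_n$, and the probability is at most $(CD)^{d+1}\exp(-L_j^{3\gamma})$.

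For (a) take $D=Cs$ and the first $i$ with $t_i\geq2s$; if $i\geq k$, use the slab in the definition of $E_*$ instead. For (b) take $D=Ce^{a_{k(s)}}$ and the first $i$ with $L_i\geq\sqrt{L_{k(s)}}$. For (c) take $D=Cs$ and $i=0$. In each case the sum of the probabilities is as claimed.
\end{proof}

We often use the following consequence of (a), \eqref{tail} and \eqref{resbd}. At time $n+s$ and over $B(y,s^{0.6})$, both $Du$ and $\cR[V]$ decay exponentially with the distance from the slab in (a), up to distances $s^c$. Thus vertical integrals cost only powers of the width of that slab. Moving a vertical cutoff which is at distance $s^c$ from the front has a negligible effect. The exceptional event and the Gaussian tails in $y$ also contribute negligibly, by H\"older's inequality, because all the fields are cut off at polynomial heights. The same remarks apply with the slab in the definition of $E_*$.

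\section{The averaged linearized equation}
For $\phi=\phi(y)$, let $V_{\phi,z_0}=\phi e_d-(z-z_0)D\phi$. This field is a Euclidean motion when $\phi$ is affine, and its symmetrized gradient is $-(z-z_0)D^2\phi$. For a symmetric $(d-1)\times(d-1)$ matrix $A$, let $V^A_{z_0}$ be the field corresponding to $\phi=\frac12Ay\cdot y$, and let $\hat V^A=(Ay,0)$. Then $V^A_{z_0}=V^A_0+z_0\hat V^A$. The \emph{residuals with mobility $\mu$} are
\begin{equation}\label{resid}
\RR^A_n=\cR_n[V^A_{z_0}]-\mu\tr A\;\partial_zu_{n+1}\qquad\text{and}\qquad\RR_n^A=\cR_n[\hat V^A].
\end{equation}
They do not depend on the horizontal origin, since, by \eqref{resbd}, $\cR_n$ vanishes on Euclidean motions. Changing $z_0$ adds a multiple of the second residual to the first.
\smallskip

Given an observable $\Phi$ and a final time $T'\le T$, we write $\psi_n=DP_{T'-n}\Phi(u_n)$. If $Z$ has order $\alpha$, then so does $Z_n=\|Z\|_{1/\alpha,n}$. Let $\theta$ and $C_2$ be the dimensional constants chosen in section~5. For $k\geq k(s_0)$, the homogenization property is the following.
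\smallskip

\noindent$\bH_k$: {\it Let $\tau=t_k$, $\sigma=\tau^\theta$, $R=\sigma^{C_2}$ and $T'=2\tau$. Assume that $u_0$ is $k$-prepared, $h^+(0,0)=0$, $Z$ has order $1/\log\tau$, and $|D\Phi(u_{2\tau},x)|\le Ze^{|x|/\tau^2}$. Then both residuals with mobility $\mu_k$, $z_0=0$ and $|A|\le1$ satisfy}
\[\big|\E\langle\psi_{\tau+1},\Gamma_{R^2}(y)\zeta(z/\sigma)\RR^A_\tau\rangle\big|\le\ee(\tau)Z_0 .\]

The choice of the constants will ensure that
\begin{equation}\label{choice}
R^{10d}\le\tau^{1/20}\qquad\text{and}\qquad\ee(t^{\theta/50})\le\ee(t)^{0.9}\ \text{ for all }t.
\end{equation}
In this section we assume $\bH_{k(s)}$ for $s_0<s\le T$. We fix $Z$ of order $2/\log T$ and $p\in\{1,2\}$. With $r=T'-n+1$, a \emph{majorant} is a constant multiple of
\[N(x,n)=\nu(r)\Pi_r(y)\quad\text{or}\quad N(x,n)=\nu(r)e^{|x|/R'},\qquad\Pi_r(y)=r^{-\frac{d-1}2}(1+|y|/\sqrt r)^{-10d}.\]
Here $\nu(r)=\ee(r)^{0.7}$ or $\nu(r)=r^{-a}$ with $0\le a\le1/4$, and $R'$ is at least $\rho_0$ and all the time lags considered. With convolution in $y$,
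\begin{equation}\label{maj}
(\bar\Gamma_s\star N)(x,n+s)\le C\big(r/(r-s)\big)^{1/4}N(x,n).
\end{equation}
For an $s$-regular point $(x,n)$ and a height $z_0$ with $|z_0-\bar z|\le\lambda_0$, we abbreviate
\[\mathcal W_s=\ell(|z-z_0|)^CZ_n\,\omega(x,n)^p\,(\bar\Gamma_s\star N)(x,n+s)\quad\text{and}\quad\zeta_s(\tilde z)=\zeta((\tilde z-z_0)/s^{1/4}).\]

\begin{lemma}\label{res}
Let $(x,n)$ be $s$-regular, and assume that $|\psi_m|\le Z_m\omega^pN(\cdot,m)$ for $m>n+s$. Let $A=A(\tilde y)$ satisfy $|A|+\sqrt s|DA|\le\bar\Gamma_s(\cdot-y)$. Then both residuals with mobility $\mu(s)$, evaluated at $\tilde x$ with the matrix $A(\tilde y)$, satisfy
\[\big|\E_n\langle\psi_{n+s+1},\zeta_s\RR^A_{n+s}\rangle\big|\le C\kappa_s\mathcal W_s,\qquad\kappa_s=\begin{cases}\ee(s)^{0.8}&\text{if }T'-n-s\geq\sqrt s,\\ \ell(s)^C&\text{otherwise.}\end{cases}\]
\end{lemma}
\begin{proof}
The bound with $\ell(s)^C$ follows from \eqref{resbd}, \eqref{drift} and Lemma~\ref{reg}(a).

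Let $s\le s_0$. The residuals with mobility $1$ vanish for a planar wave without noise. By Lemma~\ref{reg}(c) and interpolation, they are therefore $O(\delta^c(1+|\tilde z-z_0|)|A|)$ in conditional $L^4$. Taking the geometric mean with \eqref{resbd}, we gain a factor $\delta^c$, which is less than $\ee(s_0)$.

Let $s>s_0$ and $T'-n-s\geq\sqrt s$, and let $\tau$ and $R$ be as in $\bH_{k(s)}$. Replacing $A$ by $\Gamma_{R^2}\star A$ costs $s^{-1/4}\mathcal W_s$. It thus suffices to treat $\Gamma_{R^2}(\cdot-y_1)A(y_1)$ with $|y_1-y|\le s^{0.6}$, and to integrate in $y_1$. Let $n_1=n+s-\tau$, $n_2=n_1+2\tau$ and $x_1=(y_1,h^+(y_1,n_1))$. By Lemma~\ref{reg}(b), we may assume that $u_{n_1}$ is $k(s)$-prepared about $y_1$. By \eqref{lowhigh}, and since $N(\cdot,n_2)$ varies on scales much larger than $\tau^2$,
\[|\psi_{n_2}(\tilde x)|\le Z'e^{|\tilde x-x_1|/\tau^2},\qquad Z'=C\ell(s)^pN((y_1,z),n_2)\,Z_{n_2}\prod_{\rm high}X_j(x,n_2)^{p\alpha_j}.\]
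The order of $Z'$ is at most $2/\log T+2(\log s)^{-2}\le1/\log\tau$. H\"older's inequality gives
\[\|Z'\|_{\log\tau,n}\le C\ell(s)^pN((y_1,z),n_2)Z_n\omega(x,n)^p.\]
We apply $\bH_{k(s)}$ about $x_1$, conditionally on $\cF_{n_1}$. Moving $z_0$ to the height of $x_1$ costs the factor in Lemma~\ref{reg}(a). Finally, $\ell(s)^C\ee(\tau)\le C\ee(s)^{0.8}$ by \eqref{choice}.
\end{proof}

We call $(x,n)$ a \emph{renewal point} if $n\geq n_0$, no level is bad at $(x,n)$, and $B(x,\rho_0)$ meets the front. Such a point is $s$-regular for all $s$. By Lemma~\ref{reg}(c) with $s=0$, the state $u_n$, being $\cF_n$-measurable, is planar at $y$. Let $z_0$ be the height of the corresponding wave. With $\vartheta_s=\sum_{i<s}\mu(i)$, we define
\[\phi_s=\Gamma_{\vartheta_s}(\cdot-y),\qquad V_s=\zeta_sV_{\phi_s,z_0},\qquad I_s=\E_n\langle\psi_{n+s},V_s\cdot Du_{n+s}\rangle .\]
By \eqref{ward},
\[I_s-I_{s+1}=\E_n\langle\psi_{n+s+1},\cR_{n+s}[V_s]-(V_{s+1}-V_s)\cdot Du_{n+s+1}\rangle.\]
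We expand $\phi_s$ to second order at each point and use \eqref{resbd}. The main term is the first residual in \eqref{resid}, with $A=D^2\phi_s$ and mobility $\mu(s)$. The other terms contain at least three derivatives of $\phi_s$ or a derivative of the cutoff, and they contribute $O(s^{-5/4}\mathcal W_s)$. Hence, under the hypothesis on $\psi$ of Lemma~\ref{res},
\begin{equation}\label{duh}
|I_{s+1}-I_s|\le Cs^{-1}\kappa_s\mathcal W_s .
\end{equation}

The next result reduces bounds on $\psi$ to bounds on the response of $\Phi$ to slowly varying motions.

\begin{proposition}\label{renew}
Let $n_1\geq n_0$. Assume that $|D\Phi(u_{T'},\cdot)|\le Z_{T'}\omega^{p-1}N(\cdot,T')$, and that $|I_{T'-n}|\le Z_n\omega(x,n)^pN(x,n)$ at every renewal point with $n_1\le n<T'$. Then
\[|\psi_n(x)|\le C_*Z_n\omega(x,n)^pN(x,n)\quad\text{for all $x$ and }n_1\le n\le T'.\]
\end{proposition}
\begin{proof}
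Let $T_1$ be a large constant. If $T'-n\le T_1$, the claim follows from \eqref{cone} and \eqref{drift}, with $C_*=C_*(T_1)$. We continue by backward induction, using
\begin{equation}\label{back}
\psi_n(x)=\E_n\int\psi_{n+t}(\tilde x)J_t(\tilde x,x)d\tilde x,
\end{equation}
where $J$ now starts at time $n$. Write $\mathcal W=Z_n\omega(x,n)^pN(x,n)$. There are three cases.
\smallskip

Suppose that a level $j$ is bad at $(x,n)$. If $j<k$ and $t=t_{j+2}\le T'-n$, then \eqref{back}, \eqref{russo} and \eqref{drift} give
\[|\psi_n(x)|\le C\delta^{-1}t^Ce^{-L_j^2/2}C_*\mathcal W\le C_*\mathcal W.\]
Otherwise $t=T'-n\le\rho_j^C$. The final bound has one power of $\omega$ less, and so the same estimates give $|\psi_n(x)|\le C\delta^{-1}t^C\omega(x,n)^{-1}\mathcal W\le\mathcal W$.
\smallskip

If $B(x,\rho_0)$ does not meet the front, we take $t=T_1$ and obtain $|\psi_n(x)|\le Ce^{-cT_1}C_*\mathcal W$ from \eqref{bulk}.
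\smallskip

Finally, let $(x,n)$ be a renewal point. As $\delta\to0$, the kernel $J_{T_1}(\tilde x,x)$ approaches
\[\Gamma_{T_1}(\tilde y-y)\,e^{-T_1\mathcal L}(\tilde z-z_0,z-z_0),\qquad\mathcal L=-\partial_z^2+f'(q).\]
The convergence is uniform and is dominated by \eqref{cone}. The operator $\mathcal L$ has the ground state $q'$, with eigenvalue $0$, and a spectral gap. With $\mathsf m=q'(z-z_0)/\|q'\|_{L^2}^2$, it follows that
\[\int(1+|x-\tilde x|)^C\big\|J_{T_1}(\tilde x,x)-\mathsf m\,V_{T_1}\cdot Du_{n+T_1}(\tilde x)\big\|_{2,n}d\tilde x\le Ce^{-cT_1^{1/4}}+o(1).\]
Thus $|\psi_n(x)-\mathsf mI_{T_1}|\le\frac14C_*\mathcal W$ if $T_1$ is large and $\delta$ is small. Since $\mathsf m\,\ell(|z-z_0|)^C\le C$, \eqref{duh} and \eqref{maj} give
\[\mathsf m|I_{T_1}-I_{T'-n}|\le CC_*\mathcal W\sum_{T_1\le s<r}\frac{\kappa_s}s\Big(\frac r{r-s}\Big)^{1/4}.\]
The sum tends to $0$ as $T_1\to\infty$, uniformly in $r$. Indeed, $\sum_s\ee(s)^{0.8}/s$ converges, and the last $\sqrt r$ terms contribute $O(\ell(r)^Cr^{-3/8})$. Hence $|\psi_n(x)|\le(\frac12C_*+C)\mathcal W\le C_*\mathcal W$.
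\end{proof}

\section{The effective mobility}
\begin{proposition}\label{homog}
Let $k\geq k(s_0)$, $\tau=t_k$ and $\sigma=\tau^\theta$. Assume $\bB(t)$ for $t\le\tau$ and $\bH_j$ for $k(s_0)\le j<k$. Then there is $\mu_k$ such that $\bH_k$ holds and
\begin{equation}\label{cauchy}
|\mu_k-\mu(s)|\le\ell(\tau)^C\ee(s)^{0.8}\le\ee(\tau)^{1/2}\quad\text{for }\sqrt\sigma\le s\le\sigma .
\end{equation}
\end{proposition}

Iterating \eqref{cauchy} with $s=\sigma$ gives $|\mu_k-1|\le C\ee(s_0)^{1/4}$. In particular $\mu_k\in[1/2,2]$, as required.
\smallskip

In this section all the scales are powers of $\tau$, we have $\delta^{-1}\le\sigma$, and we write $\ell=\ell(\tau)$. The exponents in the bounds $\sigma^C$ depend only on $d$. We introduce the mass $\cM_r(u)=\frac12\int\zeta(|y|/r)\zeta(z/r)u\,dx$ and the three functions
\[\Theta(u_0)=\E\big\langle DP_\sigma\cM_{\sigma^2}(u_1),\Gamma_1(y)\zeta(z/\sigma)v\big\rangle,\qquad v=\cR_0[V^A_0],\quad\cR_0[\hat V^A],\quad\partial_zu_1,\]
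which we denote by $\Theta^A$, $\hat\Theta^A$ and $\Theta^\partial$. They measure the mass eventually displaced by a local residual.

By \eqref{russo}, $|\Theta|\le\sigma^C$ on the states at positive times, and, by \eqref{cone}, $|DP_1\Theta|\le e^{C\sigma-c|x|}$. Therefore \eqref{ibp}, with $n=\sigma^2-1$, and \eqref{cone} give, for $\Theta_*=P_{\sigma^2}\Theta$,
\begin{equation}\label{smooth}
|D\Theta_*(u,x)|\le\sigma^Ce^{-|x|/\sigma^3}\quad\text{for every state }u.
\end{equation}
The symmetry $u\mapsto-u(y,-z)$ fixes the state $q=q(z)$ and changes the sign of $\hat\Theta^A$. Hence $P_n\hat\Theta^A(q)=0$ for all $n$. By horizontal isotropy, $P_n\Theta^A(q)$ is a multiple of $\tr A$.

\begin{lemma}\label{mix}
Let $\sigma\le t_i\le\sqrt\tau$. If $u$ is $i$-prepared and its front over $\{|y|\le t_i^2\}$ lies in $\{|z|\le\sqrt\sigma\}$, then each of the three functions satisfies
\[|P_{t_i}\Theta_*(u)-P_{t_i}\Theta_*(q)|\le\sigma^Ct_i^{-1/200}.\]
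\end{lemma}
\begin{proof}
We join $u$ to $q$ by the path $\min(u,q(z-a))$, with $a$ increasing from $-\infty$ to $0$, followed by $\max(\min(u,q),q(z-a))$, with $a$ decreasing from $+\infty$ to $0$. Its variation at each $x$ is at most $4$. Along the path, $\osc$ never exceeds the larger of its initial value and $2q^{-1}(b)$. Hence all its states are $i$-prepared and satisfy essentially the same height bound. It suffices to bound $\psi_0$ for these states, with $\Phi=\Theta_*$ and $T'=t_i$, in setting (I) at level $i$.

Suppose that Proposition~\ref{renew} applies with $Z=1$, $p=1$ and $N=\sigma^Cr^{-a}\Pi_r$. Then \eqref{back} and \eqref{russo}, with $t=n_0$, give
\[|\psi_0(x)|\le\sigma^Ct_i^{-a+o(1)}\ell(|y|)\Pi_{t_i}(y).\]
The regions $\{|z|\geq\sigma\}$ and $\{|y|\geq t_i^2/2\}$ contribute negligibly, by \eqref{cone}, \eqref{bulk} and \eqref{russo}. Thus the difference in the statement is at most $\sigma^Ct_i^{-a+o(1)}$.

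It remains to estimate $I_r$, where $r=t_i-n$, at a renewal point $(x,n)$. If $r\le\sigma^{100}$ or $|y|\geq r^{0.6}$, then \eqref{smooth} gives $|I_r|\le\sigma^Cr^{-1/4}\Pi_r(y)$. Otherwise $V_r$ is nearly constant in $\{|\tilde x|\le\sigma^4\}$, and
\[I_r=\phi_r(0)\,\E_n\,Y\Theta(u_{t_i+\sigma^2})+O(\sigma^Cr^{-1/4}\Pi_r(y)).\]
Here $Y$ is the generator of the vertical translations, which commutes with the semigroup. Translating the state in $\Theta$ is the same as translating the cutoffs and the vector field. The cutoffs are far from the front, so, up to negligible terms,
\[Y\hat\Theta^A=Y\Theta^\partial=0\qquad\text{and}\qquad Y\Theta^A=\hat\Theta^A.\]
For $\hat\Theta^A$ and $\Theta^\partial$ we may therefore take $a=1/4$. This proves the lemma for them with the exponent $1/5$, and the proof allows $3\sqrt\sigma$ in place of $\sqrt\sigma$.

For $\Theta^A$ we apply this result to the state at time $t_i-t_{k(r)}$, which is $k(r)$-prepared by Lemma~\ref{reg}(b). Since $P_m\hat\Theta^A(q)=0$ for all $m$, we find $|\E_n\hat\Theta^A(u_{t_i+\sigma^2})|\le\sigma^Cr^{-1/105}$. Thus we may take $a=1/105$.
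\end{proof}

We now choose the constants. First, $t_i=\sigma^{C_1+o(1)}$, with $C_1$ so large that the bound of Lemma~\ref{mix} is at most $\sigma^{-1}$. Next, $R=\sigma^{C_2}$, with $C_2\geq4C_1$ large, as required in Step~4 below. Finally, we take $\theta$ and then $\beta$ so small that \eqref{choice} holds.

\begin{proof}[The proof of Proposition~\ref{homog}]
\emph{Step 1: the definition of $\mu_k$.} Let $m=t_i+\sigma^2$. For the solution which starts at $q$, consider
\[\E\big\langle DP_\sigma\cM^{a}(u_{m+1}),a'(y)\partial_zu_{m+1}\big\rangle,\qquad\cM^a(u)=\tfrac12\int a(y)\zeta(z/\sigma^2)u\,dx.\]
This is a translation invariant bilinear form in $(a,a')$. If $a'\equiv1$, it equals $\int a$, up to a negligible relative error, by \eqref{ward} with $V=e_d$. Hence it equals $\int a'$ if $a\equiv1$, and so $P_m\Theta^\partial(q)-1$ is negligible. We define $\mu_k$ by
\[P_m\Theta^A(q)=\mu_k\tr A\;P_m\Theta^\partial(q).\]
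Let $\sqrt\sigma\le s\le\sigma$. By horizontal stationarity and \eqref{cone}, we may replace $\Gamma_1$ by $\Gamma_s$ in these quantities. Proposition~\ref{renew} applies to $\Phi=\cM_{\sigma^2}$ and $T'=m+1+\sigma$, with $N=Ce^{|x|/\tau^2}$, because an integration by parts gives $|I_r|\le C$. Lemma~\ref{res}, used at time $m-s$, now gives \eqref{cauchy}.
\smallskip

From here on, $u_0$, $\Phi$ and $Z$ are as in $\bH_k$. Let $n_2=\tau+1+\sigma$ and $\cM=\cM_{R^2}$. We are going to write
\begin{equation}\label{decomp}
P_{2\tau-n_2}\Phi=\chi\cM+\tilde\Phi,
\end{equation}
where $\chi$ is insensitive to local changes of the state and $\tilde\Phi$ responds weakly to slowly varying motions.
\smallskip

\emph{Step 2: the factor $\chi$.} Let $V^*$ be the field $V_\tau$ with $(y,z_0)=0$. Let $i_0=c_0\log\tau$, with $c_0$ small, and $T''=2\tau-i_0-1$. We define an observable $\chi_0$ by
\[\chi_0(u_{T''})=\E_{T''}\big[\Phi(u_{2\tau})M_{i_0}(V^*\cdot Du_{T''+1})\big],\]
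where $M_{i_0}$ starts at time $T''+1$. Outside $E_*$ we have $\|V^*\cdot Du\|_{L^1}\le\ell^C$, and $\cR[V^*]$ has size $\ell^C/\tau$ in $L^1$. We use \eqref{ibp} once and \eqref{ward} $i_0$ times. The errors are of size $e^{-ci_0}\ell^C$ and $e^{Ci_0}\ell^C/\tau$. Hence, if $n\le T''$ and the level $k$ is not bad at some point at time $n$,
\begin{equation}\label{chi1}
\E_n\chi_0(u_{T''})=\E_n\langle D\Phi(u_{2\tau}),V^*\cdot Du_{2\tau}\rangle+O(\tau^{-c}Z_n).
\end{equation}

The derivative of $\chi_0$ has two terms. In the first, $\Phi$ is differentiated, and we use the $L^2$ bound on $M_{i_0}$ with $\|V^*\|_{L^2}\le C\tau^{-(d-1)/4+1/8}\le C\tau^{-3/8}$. In the second, the adapted integrands of $M_{i_0}$ are differentiated. Undoing the integration by parts, we get $D\Phi$ applied to a function of size $e^{Ci_0}\|V^*\|_\infty$ which decays exponentially away from $x$. If $c_0$ is small, it follows that
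\[|D\chi_0(u_{T''},x)|\le\tau^{-1/4}Z_{T''}e^{|x|/\tau^2}.\]

By Lemma~\ref{reg}(a), Proposition~\ref{renew} applies to both $\Phi$ and $\tau^{1/4}\chi_0$, with $p=1$ and $N=\ell^Ce^{|x|/\tau^2}$. With $\chi=P_{T''-n_2}\chi_0$, we get
\begin{equation}\label{chi2}
|\psi_n|\le\ell^CZ_n\omega e^{|x|/\tau^2},\qquad|D\chi(u_{n_2})|\le\ell^C\tau^{-1/4}Z_{n_2}\omega e^{|x|/\tau^2},\qquad|\chi(u_{n_2})|\le\ell^CZ_{n_2}\omega(0,n_2).
\end{equation}
The last bound follows from \eqref{chi1} if the level $k$ is not bad at $(0,n_2)$, and from $|\chi|\le\tau^CZ_{n_2}$ if it is.
\smallskip

\emph{Step 3: the remainder.} Define $\tilde\Phi$ by \eqref{decomp}. We claim that it satisfies the hypotheses of Proposition~\ref{renew} with
\[T'=n_2,\qquad n_1=\tau,\qquad p=2\qquad\text{and}\qquad N=\ell^C\ee(r)^{0.7}e^{|x|/R}.\]
The final bound, and the bound at the renewal points with $|x|\geq R^2/2$, follow from \eqref{chi2}. Let $(x,n)$ be a renewal point with $|x|\le R^2/2$, and let $r=n_2-n$. We compare the responses of $P_{2\tau-n_2}\Phi$ and $\chi\cM$ to $V_r\cdot Du_{n_2}$, with all the errors measured in units of $\ell^CZ_n\omega(x,n)$.

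The first response is $I_r$ for $\Phi$. By \eqref{duh} and \eqref{chi2}, it differs from $I_{2\tau-n}$ by $O(\ee(r)^{0.7})$. Replacing $V_{2\tau-n}$ by $V^*$ costs $R^2\tau^{-1/2}$. By \eqref{chi1}, the first response is therefore $\E_n\chi(u_{n_2})+O(\ee(r)^{0.7})$.

In the second response, the term with $\cM D\chi$ is $O(R^{2d}\tau^{-1/4})$. The quantity $\langle D\cM,V_r\cdot Du_{n_2}\rangle$ is bounded, and it equals $1+O(r^{-1/4})$ on the event of Lemma~\ref{reg}(a). Thus the second response is $\E_n\chi(u_{n_2})+O(r^{-1/4})$, and the claim follows.

We write $\Gamma_{R^2}=\Gamma_{R^2-\sigma}\star\Gamma_\sigma$ and apply Lemma~\ref{res} to $\tilde\Phi$, with $s=\sigma$, at the front points at time $\tau-\sigma$. We use \eqref{cauchy} to pass from $\mu(\sigma)$ to $\mu_k$. By \eqref{choice}, the contribution of $\tilde\Phi$ to the left side of $\bH_k$ is at most
\[\ell^C\ee(\sigma)^{0.7}\ee(\sigma)^{0.8}Z_0\le\ell^C\ee(\tau)^{1.35}Z_0\le\tfrac12\ee(\tau)Z_0 .\]
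This product of two gains is what allows the induction to continue.
\smallskip

\emph{Step 4: the product.} We write $\Gamma_{R^2}=\Gamma_{R^2-1}\star\Gamma_1$. For $|y_1|\le R^2/2$, let $v=\Gamma_1(y-y_1)\zeta(z/\sigma)\RR_\tau^A$, and let $\cM'$ be $\cM_{\sigma^2}$ centered at $y_1$. In $B((y_1,0),\sigma^2)$, the derivative of $\chi(\cM-\cM')$ is $(\cM-\cM')D\chi$. By \eqref{russo} and \eqref{chi2}, we may therefore replace $\cM$ by $\cM'$, and then \eqref{ibp} gives
\[\E\langle DP_\sigma(\chi\cM)(u_{\tau+1}),v\rangle=\E[\chi(u_{n_2})\mathfrak m(y_1)]+O(\tau^{-1/8}Z_0),\qquad\mathfrak m(y_1)=\cM'(u_{n_2})M_\sigma(v).\]
We have $\|\mathfrak m(y_1)\|_4\le\sigma^C$. By \eqref{ibp} again, $\E_\tau\mathfrak m(y_1)$ is, up to a negligible error, $\Theta^A-\mu_k\tr A\,\Theta^\partial$ or $\hat\Theta^A$, evaluated at the translate of $u_\tau$ by $y_1$.

We condition on $\cF_{\tau-m}$. Outside an event of negligible probability, $u_{\tau-m}$ satisfies the hypotheses of Lemma~\ref{mix} about every such $y_1$. This follows from Lemma~\ref{reg}(b) with $s=t_i^{20}$ and the definition of $E_*$. By the choice of $\mu_k$, the conditional mean of $\mathfrak m(y_1)$ is then $O(\sigma^{-1})$.

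By \eqref{cone} and the decay of the integrands of $M_\sigma$, the variable $\mathfrak m(y_1)$ depends negligibly on the later noise at horizontal distance more than $t_i^2$ from $y_1$. Hence, if $C_2$ is large,
\[\Big\|\int\Gamma_{R^2-1}(y_1)\mathfrak m(y_1)dy_1\Big\|_2\le C\sigma^{-1}+\sigma^C(t_i^2/R)^{(d-1)/2}\le C\sigma^{-1}.\]
Since $\|\chi(u_{n_2})\|_2\le\ell^CZ_0$, the contribution of $\chi\cM$ is at most $\ell^C\sigma^{-1}Z_0\le\frac12\ee(\tau)Z_0$.
\end{proof}

\section{The asymptotics of the kicked Allen-Cahn equation}
We first prove a weak form of the barrier property at the next scale.

\begin{lemma}\label{weak}
Let $t>t_*$ and assume $\bB(t')$ for $t'\le t/2$. Let $\varphi_0\in\cG(t)$, $\varphi_n=e^{n\mu(\sqrt t)\Delta}\varphi_0$, $u_0=q(z-\varphi_0)$ and $\lambda_*=\lambda(t^{1/20})$. With probability at least $1-1/t$,
\[|h^\pm(y,n)-\varphi_n(y)|\le C\lambda_*\quad\text{for all }|y|\le t^3\text{ and }n\le t.\]
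\end{lemma}
\begin{proof}
By Proposition~\ref{homog}, section~4 applies in setting (II) with $T=t$. By translation and a union bound, it suffices to treat $|y|\le d$, $\varphi_0(0)=0$ and one time $T'\le t$, with an exceptional probability $t^{-4d}$. Let
\[\Phi(u)=-\tfrac12\int\Gamma_1(y)\zeta(z/t^2)u\,dx.\]
By the descent in the proof of Lemma~\ref{reg}, outside an event of probability $\exp(-(\log t)^{\gamma/2})$, the cylinders over $\{|y|\le t^2\}$ at the level of width $\lambda_*$ are flat. Then \eqref{tail} gives $|\Phi(u_{T'})-h^\pm(y,T')|\le C\lambda_*$ for $|y|\le d$.

An integration by parts shows that $|I_r|\le C\Pi_r(y)$ at every renewal point. Proposition~\ref{renew} yields
\begin{equation}\label{kernel}
|\psi_n(x)|\le C\omega(x,n)\Pi_{T'-n+1}(y).
\end{equation}

We first estimate the fluctuations. Let $p=4d\log t$. By \eqref{lowhigh}, the supremum of $\omega$ over $|x|\le t^2$ and $n\le t$ has $L^{2p}$ norm at most $\Omega=\exp(C(\log t)^{3\beta/10})$. The gradient of $\E_{n+1}\Phi(u_{T'})$ with respect to $W_n$ is
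\[\delta K\star\big(g(u(\cdot,n+))\,S'(n+1,n)^*\psi_{n+1}\big),\]
and the factor $g$ is supported on the front. The Gaussian Poincar\'e inequality in $L^p$, Burkholder's inequality and \eqref{kernel} give
\[\|\Phi(u_{T'})-\E\Phi(u_{T'})\|_p\le Cp^2\,\Omega\,\lambda_*^{1/2}\Big(\sum_{r\le t}\|\Pi_r\|_{L^2}^2\Big)^{1/2}.\]
Since $d\geq3$, the sum is $O(\log t)$. By \eqref{growth}, the right side is at most $\lambda_*$. Hence $|\Phi(u_{T'})-\E\Phi(u_{T'})|\le3\lambda_*$ outside an event of probability $3^{-p}$.

It remains to show that $\E\Phi(u_{T'})=\varphi_{T'}(0)+o(1)$. Consider the data $q(z-\alpha\varphi_0)$ with $0\le\alpha\le1$. For $\alpha=0$ the mean is zero by symmetry, and its derivative in $\alpha$ is $-\langle\psi_0,\varphi_0\,q'(z-\alpha\varphi_0)\rangle$. Let
\[V_n=\zeta(z/t^{1/4})V_{\varphi_n,0}\quad\text{and}\quad I'_n=\E\langle\psi_n,V_n\cdot Du_n\rangle.\]
By \eqref{kernel}, the region $\{|y|\geq t^{0.6}\}$ contributes $o(1/t)$ to each of the terms below. The derivative is then $-I'_0+o(1)$, while $-I'_{T'}=\varphi_{T'}(0)+o(1)$.

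As for \eqref{duh}, $I'_n-I'_{n+1}$ is, up to $O(t^{-5/4})$, the expected pairing of $\psi_{n+1}$ with the residual with $A=D^2\varphi_n$ and mobility $\mu(\sqrt t)$. It is always $O(\ell(t)^C/t)$. If $\sqrt t\le n\le T'-\sqrt t$, we take $s=\sqrt t$, write $A=\int A\,\Gamma_s(\cdot-y)dy$, and apply Lemma~\ref{res} at the front points at time $n-s$. This gains the factor $\ee(\sqrt t)^{0.8}$. Hence $I'_0-I'_{T'}=o(1)$, and we conclude by integrating in $\alpha$.
\end{proof}

\begin{proposition}\label{barrier}
The property $\bB(t)$ holds for all $t\geq t_*^{1/2}$, and $\mu(s)$ converges, as $s\to\infty$, to a limit $\mu$ with $|\mu-1|\le C\ee(s_0)^{1/4}$.
\end{proposition}
\begin{proof}
We know $\bB(t)$ for $t\le t_*$. Let $t>t_*$ and assume $\bB(t')$ for $t'\le t/2$. Let $\bar\lambda$ be a large multiple of $\lambda_*$, and let $\kappa=\exp(-\sqrt{\lambda_*})$, which is negligible at scale $t$.

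An \emph{attempt} at time $n_1$ and height $H$ consists of two processes in $\R^d$, driven by the given noise. The first, $U$, is the solution with $U_{n_1}=q(z-\varphi_{n_1}-H)$. The second, $U'\le U$, is obtained by also applying $v\mapsto\max(v-\kappa,-1)$ at each integer time $n\geq n_1$. The attempt breaks down at the first time $n$ at which one of the following is violated over $[-t^2,t^2]^{d-1}$:
\[U_n\le-b\ \text{ for }z\le\varphi_n+H-\bar\lambda,\qquad U'_n\geq b\ \text{ for }\varphi_n+H+\bar\lambda\le z\le t^3.\]
Telescoping and \eqref{russo} give $\E(U_n-U_n')(x)\le t^C\kappa$, and both functions are Lipschitz. By Lemma~\ref{weak} and \eqref{tail}, an attempt breaks down by time $t$ with probability at most $2/t$.
\smallskip

Let $u$ be any solution as in $\bB(t)$, and let $\cD'$ be the set of points of $\cD$ at distance more than $\sqrt t/2$ from $\partial\cD$. Suppose that $H\geq4\bar\lambda$ and $n_1\geq\bar\lambda$, and that
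\begin{equation}\label{restart}
u_n\geq b\ \text{ on }\cD\cap\{z>\varphi_n+H-2\bar\lambda\}\quad\text{for all }n\le n_1 .
\end{equation}
By \eqref{tail}, $U'_{n_1}\le u_{n_1}$ in $\cD'$. Before the breakdown, \eqref{tail} also shows that, on $\partial\cD'$, we have $u\geq1-Ce^{-c\bar\lambda}$ above $\varphi+\bar\lambda$ and $U\le-1+Ce^{-c\bar\lambda}$ below it. The error produced by the boundary in one time step is thus less than $\kappa$, and the inequality $U'_n\le u_n$ persists in $\cD'$.

We stop the attempt at its breakdown, or at any earlier time. We use \eqref{speed} for the last step and for $z\geq t^3$. Then \eqref{restart} holds at the stopping time with $H+4\bar\lambda$ in place of $H$, and we start a new attempt there. By \eqref{speed}, the first attempt can start at $n_1=\bar\lambda$ with $H=C\bar\lambda$.
\smallskip

Let $B=2(\log t)^{4\gamma}$, and let $\mathcal I$ be a set of at most $B$ times. We run the procedure with forced stops at the times $i+1$, $i\in\mathcal I$. It then depends neither on $u$ nor on the $W_i$ with $i\in\mathcal I$. The probability of $2B$ breakdowns is at most $2^{3B}(2/t)^{2B}$. If there are fewer, the conclusion of $\bB(t)$ holds, whatever these $W_i$ are, because $CB\bar\lambda\le\pi(t)$ by \eqref{growth}. There are at most $(2t)^B$ sets $\mathcal I$. Hence the event $E$ that the conclusion is violated satisfies $\mathbb P(D_E\le B)\le e^{-B}$, and so $\cp E\le2e^{-B}$. This proves $\bB(t)$.
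\smallskip

Now \eqref{cauchy} holds for all $k\geq k(s_0)$. It shows that the oscillation of $\mu(\cdot)$ on $[s,s^{3/2}]$ is at most $2\ee(s)^{1/2}$ for large $s$. These bounds are summable along $s_i=\exp((3/2)^i)$, and therefore $\mu(s)$ converges.
\end{proof}

Theorem~\ref{flat} follows from $\bB(t)$ with $\varphi_0=0$, \eqref{speed} and the Borel-Cantelli lemma. It remains to pass to the macroscopic limit.

\begin{proof}[The proof of Theorem~\ref{main}]
We denote the macroscopic time by $s$. For small $\ep$, let $t=t_\ep$ be a power of $2$ such that $\ep t/\lambda(t)$ is bounded above and below, and let $R=\sqrt t\log t$. Then
\[\pi(t)=o(\ep t)\qquad\text{and}\qquad\ep^2R^3=o(1).\]
For each such $t$ we consider polynomially many copies of $\bB(t)$, in cubes $(-R,R)^d$. Their origins and starting times are the integer points up to $t^3$. Their orientations belong to a $t^{-3}$-net of the orthogonal group. Their barriers agree for $|y|\le dR$ with $\frac12Ay\cdot y$, where $A$ belongs to a $t^{-3}$-net of $\{|A|\le\lambda(t)\log t/t\}$. By the Borel-Cantelli lemma, almost surely all of them hold for all large $t$. We fix such a realization, and we consider $u^\ep$ only at times in $\ep^2\mathbb N$.
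\smallskip

Let $\phi$ be smooth and $(x_\ep,s_\ep)\to(\hat x,\hat s)$, with $D\phi(\hat x,\hat s)\neq0$. Assume that $u^\ep(x_\ep,s_\ep)<b$ and that, in a fixed neighborhood and up to time $s_\ep$,
\[u^\ep\geq b\quad\text{on }\{\phi>\phi(x_\ep,s_\ep)+C\ep\}.\]
If $\hat s=0$, assume also that $u^\ep(\cdot,0)\geq b$ near $\hat x$. We claim that
\begin{equation}\label{super}
\phi_s\geq\mu\tr\big[(I-\widehat{D\phi}\otimes\widehat{D\phi})D^2\phi\big]\quad\text{at }(\hat x,\hat s).
\end{equation}
We use microscopic coordinates centered at $x_\ep/\ep$, with $e_d=\widehat{D\phi}(x_\ep,s_\ep)$, in which $s_\ep$ corresponds to the time $t$. Let $A=-D^2_y\phi/|D\phi|$ and $v=-\phi_s/|D\phi|$ at $(x_\ep,s_\ep)$. In $(-R,R)^d$ and for $n\le t$, we have
\[u_n\geq b\quad\text{on }\{z>\ep(\tfrac12Ay\cdot y+v(n-t))+C\}.\]
If \eqref{super} is false, then $v\geq\mu\tr(A+\eta I)+\eta$ for some $\eta>0$ and all small $\ep$. Take the barrier
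\[\varphi_0=\ep\big(\tfrac12(A+\eta I)y\cdot y-vt\big)+C.\]
The initial condition of $\bB(t)$ holds, and so does the boundary condition, since $\eta R^2\gg t$. Passing to the nets changes only the constant $C$. We conclude that $u_t(0,z)\geq b$ for $z\geq-\eta\ep t+o(\ep t)$, which contradicts $u_t(0)<b$.

If $s_\ep<\ep^2t$, we start instead at the initial time, when $u\geq b$ in the whole cube. We replace $v$ in $\varphi_0$ by a large positive constant and reach the same contradiction. This proves the claim.
\smallskip

The function $\phi=r^2-|x-\bar x|^2-4d\mu(s-\bar s)$ violates \eqref{super} wherever $D\phi\neq0$. Suppose that $u^\ep\geq b$ in $B(\bar x,2r)$ at the times near $\bar s>0$, or at $\bar s=0$. We apply the claim at the first time after $\bar s$ at which $u^\ep<b$ somewhere in $\{\phi\geq0\}$. By \eqref{speed}, $\phi=O(\ep)$ at such a point. It follows that, for small $\ep$,
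\begin{equation}\label{ball}
u^\ep\geq b\quad\text{in }B(\bar x,r/2)\times[\bar s,\bar s+r^2/(8d\mu)].
\end{equation}

Let $\underline\chi$ be the lower half-relaxed limit of $1_{\{u^\ep\geq b\}}$. We show that it is a supersolution of \eqref{ls}. It is locally constant where it equals $1$. Let $\underline\chi-\phi$ have a strict local minimum at a point $(\hat x,\hat s)$ where $\underline\chi=0$ and $\hat s>0$.

If $D\phi\neq0$ there, we apply the claim at points which maximize $\phi$ on $\{u^\ep<b\}$, locally and up to $\ep$. If $D\phi=0$, then, by Barles and Georgelin \cite{bg}, it suffices to show that $\phi_s\geq0$ when also $D^2\phi=0$. If $\phi_s<0$, then, for every $M$ and all small $h$, we have $\underline\chi(\cdot,\hat s-h)=1$ on $\overline B(\hat x,M\sqrt h)$. For large $M$, \eqref{ball} gives $\underline\chi(\hat x,\hat s)=1$, a contradiction.

Moreover, \eqref{ball} with $\bar s=0$ shows that $\underline\chi(\cdot,0)=1$ on $\{w_0>0\}$. The function $\min(w_+,1)$ is a uniformly continuous solution of \eqref{ls}, and the comparison principle (see \cite{bss}) gives $\underline\chi\geq\min(w_+,1)$. Thus, for small $\ep$, $u^\ep\geq b$ on any given compact subset of $\{w>0\}$. By \eqref{speed} and \eqref{tail}, $u^\ep\to1$ locally uniformly there for positive times. The argument in $\{w<0\}$ is symmetric. Finally, $\mu_\delta\to1$ by Proposition~\ref{barrier}.
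\end{proof}

\end{document}
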